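\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GC}{\operatorname{GCdim}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\tb}{\operatorname{tb}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\parskip2pt

\title[Quasiconformal images of vertical lines]{Quasiconformal images of
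vertical lines in the first Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vertical axis of the first Heisenberg group has Hausdorff dimension
two, and Heinonen and Semmes asked whether a quasiconformal map can make
it rectifiable. We show that its dimension can be lowered to any value in
$(1,2)$, so that its global conformal dimension is one. More generally,
we compute the global conformal dimension of the union of the vertical
lines over a class of planar Cantor sets. We also prove that a
quasiconformal map which is a uniform limit of contactomorphisms never
makes the axis rectifiable.
\end{abstract}

\maketitle

\section{Introduction}

Let $\He=\C\times\R$ be the first Heisenberg group, with coordinates
$(z,t)$ and Carnot--Carath\'eodory distance $d$. On the vertical axis
$V=\{z=0\}$, this distance is a multiple of $|t-t'|^{1/2}$. Thus $V$ has
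Hausdorff dimension $2$, although as an abstract metric space it is
quasisymmetric to a line. The extent to which maps of the whole group can
reduce the dimension of a set $A\subset\He$ is measured by the
\emph{global conformal dimension}
\begin{equation}\label{GC}
\GC A=\inf\{\dim f(A): f\colon\He\to\He\ \text{quasiconformal}\},
\end{equation}
where $\dim$ is Hausdorff dimension with respect to $d$. Clearly
$1\le\GC V\le2$. Heinonen and Semmes \cite[Question~25]{HS} asked whether
$f(V)$ can be a locally rectifiable curve.

The difficulty is that a quasiconformal map must respect the contact
structure. Flows \cite{KR} and lifts of planar area-preserving maps
\cite{CT} are the standard sources of examples, and lifts send vertical
lines to vertical lines. Balogh \cite{Ba} showed that the dimensions of
suitable Cantor sets can be distorted arbitrarily. Tyson \cite{Ty} studied
the Assouad version of \eqref{GC}, proving that it vanishes for sets of
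Assouad dimension less than one. Austin \cite{Au} obtained maps whose
Jacobians are comparable to exponentials of certain logarithmic
potentials, and the increase in dimension of horizontal lines is estimated
in \cite{BTW}. Curves of dimension less than $2$ that satisfy a vertical
cone condition were built in \cite{AY}. As far as we know, none of this
work decides whether $\GC V<2$.

We address three problems:

\noindent(i) to determine $\GC V$;

\noindent(ii) to do the same for large families of vertical lines;

\noindent(iii) to identify an obstruction to making $V$ rectifiable.

The first two are solved by one construction. Fix $k\ge1$ disjoint closed
discs of equal radius $\rho$ in the open unit disc of $\C$, with centres
$c_1,\dots,c_k$. Let $E$ be the attractor of the maps
$z\mapsto c_i+\rho z$. Its Euclidean dimension
$\ell=\log k/\log(1/\rho)$ can be arbitrarily close to $2$. The choice
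$k=1$, $c_1=0$ gives $E\times\R=V$.

\begin{theorem}\label{main}
Let $1<\beta<2$. There is a quasiconformal homeomorphism $f$ of $\He$ such
that
\begin{equation}\label{power}
d(f(p),f(q))\asymp d(p,q)^\beta\qquad
\text{whenever }p\in E\times\R,\quad d(p,q)\le1.
\end{equation}
It is the identity for $|z|\ge1$, and is a uniform limit of
contactomorphisms. Off $E\times\R$ it is smooth, with Jacobian
$J_f\asymp\min\{1,\dist(z,E)\}^{4(\beta-1)}$.
\end{theorem}

Here $\asymp$ means equality up to bounded positive factors. Every
vertical line over $E$ is therefore sent to a curve of dimension
$2/\beta$.

\begin{cor}\label{dimension}
We have $\GC(E\times\R)=1+\ell/2=\frac12\dim(E\times\R)$. In particular
$\GC V=1$, and every number in $(1,2)$ is the dimension of a
quasiconformal image of $V$.
\end{cor}

For (iii), the obstruction is Bennequin's inequality.

\begin{theorem}\label{rigid}
Let $f$ be a quasiconformal homeomorphism of $\He$. Suppose that, on each
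relatively compact open subset of $\He\setminus V$, it is a uniform limit
of smooth contact embeddings. Then no non-degenerate segment of $V$ has
rectifiable image under $f$.
\end{theorem}

The hypothesis holds for every $f$ that is a smooth diffeomorphism off
$V$, and for the maps of Theorem~\ref{main}. We do not settle the question
of Heinonen and Semmes without this hypothesis. Theorem~\ref{main} and
Corollary~\ref{dimension} are unconditional.

After the preliminaries in Section~\ref{review}, we move $V$ onto an
almost horizontal helix in Section~\ref{helix}. The important point is
that the geometry of this map near $V$ stays bounded as the helix
flattens. Section~\ref{lines} repeats the operation at all scales, in the
manner of Nash's spirals \cite{Na} and the snowflakes of David and Toro
\cite{DT}. Distortion would accumulate in the process, and the
normalization that prevents this is established in Section~\ref{normal}.
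Theorem~\ref{rigid} is proved in Section~\ref{axis}.

\section{A brief review of contact maps of $\He$}\label{review}

Write $z=x+iy$. The group law and contact form are
\[
(z,t)(z',t')=(z+z',\ t+t'-\Im(\bar zz')),\qquad \alpha=dt+x\,dy-y\,dx.
\]
The left-invariant fields $X=\partial_x+y\partial_t$ and
$Y=\partial_y-x\partial_t$ are an orthonormal frame of $\ker\alpha$, and
$d(0,(z,t))\asymp|z|+|t|^{1/2}$. We denote left translations by $L_p$,
with $L_a=L_{(a,0)}$ for $a\in\C$, and dilations by
$\delta_r(z,t)=(rz,r^2t)$. Set
\[ U_r=\{|z|\le r\},\qquad U=U_1.\]
Radial segments in the planes $t=\text{const}$ are horizontal. Matrices
carry the operator norm. For a matrix-valued function $F$, we write
$|\nabla F|$ for the largest norm of its derivative along a unit
horizontal vector.

Until Section~\ref{axis}, a \emph{contactomorphism} is a smooth
diffeomorphism $g$ with $g^*\alpha=\lambda_g\alpha$ and $\lambda_g>0$. Let
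$M_g$ be the matrix of $dg|_{\ker\alpha}$ in the frame $X,Y$. Then
\[
M_{g\circ h}=(M_g\circ h)M_h,\qquad\det M_g=\lambda_g,\qquad
J_g=\lambda_g^2.
\]
A Hamiltonian $h$ generates the contact vector field
\begin{equation}\label{ham}
Z_h=h\,\partial_t+\tfrac12\big((Xh)Y-(Yh)X\big),\qquad
\mathcal L_{Z_h}\alpha=(\partial_th)\,\alpha.
\end{equation}
By cutting off Hamiltonians, an isotopy of contact embeddings defined near
a compact set, starting at the inclusion, extends from that set to a
compactly supported contact isotopy \cite{Ge}. We apply this in open
subsets of $\He/2\pi\Z=\C\times(\R/2\pi\Z)$ and lift the result to $\He$.

We need the following standard facts \cite{KR,HK}. A homeomorphism $f$ of
$\He$ is quasiconformal if and only if it is \emph{quasisymmetric},
meaning that
\[
\frac{d(f(p),f(q))}{d(f(p),f(q'))}\le
\eta\Big(\frac{d(p,q)}{d(p,q')}\Big)
\]
for some homeomorphism $\eta$ of $[0,\infty)$. A contactomorphism of $\He$
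with $|M_g|\,|M_g^{-1}|\le K$ is quasisymmetric with $\eta$ depending only
on $K$. A sequence of $\eta$-quasisymmetric homeomorphisms that converges
at two points to distinct limits has a subsequence converging locally
uniformly, together with its inverses, to an $\eta$-quasisymmetric
homeomorphism. Finally,
\begin{equation}\label{volume}
d(f(p),f(q))^4\asymp\operatorname{vol}f(B)=\int_BJ_f,\qquad B=B(p,d(p,q)),
\end{equation}
with constants depending only on $\eta$.

Call a contactomorphism $g$ of $\He$ \emph{$K$-admissible} if it is the
identity outside some $U_r$ with $r<1$, and
\[ |M_g|,\quad |M_g^{-1}|,\quad |\nabla M_g|,\quad d(p,g(p))\ \le\ K\]
everywhere. Compositions of admissible maps are admissible, with
controlled constant. A contactomorphism that is supported in such a $U_r$
and commutes with a non-trivial vertical translation is admissible, by
compactness.

\begin{ex}\label{gather}
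Let $(D_j)$ and $(D_j')$ be two finite families, each consisting of
disjoint closed discs in the open unit disc, all of one radius. Choose a
compactly supported diffeomorphism $\gamma$ of the open unit disc that
agrees near each $D_j$ with the translation onto $D_j'$. The complement of
the discs is connected, so by Moser's theorem \cite{Mo} we may take
$\gamma$ to preserve area.

Put $\vartheta=x\,dy-y\,dx$. Then $\vartheta-\gamma^*\vartheta=du$ with
$u$ compactly supported in the open unit disc, and
\[\Gamma(z,t)=(\gamma(z),\,t+u(z))\]
is admissible. On each $D_j\times\R$ it is a left translation onto
$D_j'\times\R$, since two lifts of a planar translation differ by a
vertical one.
\end{ex}

A metric on $\ker\alpha$ is given by a field $P$ of positive symmetric
$2\times2$ matrices. The standard metric is $I$, and the pull-back is
$g^*P=M_g^\top(P\circ g)M_g$. Let $\cP(m)$ be the set of smooth metrics on
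$U$ such that
\[ m^{-1}I\le P\le mI,\qquad |\nabla P|\le m.\]
A $K$-admissible map pulls $\cP(m)$ back into $\cP(m')$, where $m'$
depends only on $m$ and $K$.

\section{Maps modelled on a helix}\label{helix}

The map
\begin{equation}\label{twist}
T(z,t)=\Big(\frac{\e^{it}z}{\sqrt{1-|z|^2}},\ t\Big),\qquad
T^{-1}(w,t)=\Big(\frac{\e^{-it}w}{\sqrt{1+|w|^2}},\ t\Big)
\end{equation}
is a diffeomorphism from $\{|z|<1\}$ onto $\He$. In polar coordinates
$\alpha=dt+|z|^2d\theta$, whence $T^*\alpha=\alpha/(1-|z|^2)$. Up to
normalization, $T^{-1}$ is the twisting map used in \cite{EKP}.

For $\sigma\ge0$, put $b=\sqrt{1+\sigma^2}$ and
$B=\operatorname{diag}(b^2,b^{-2})$, acting on $\C=\R^2$. The affine map
\[
A_\sigma(w,t)=L_\sigma(Bw,t)=(\sigma+Bw,\ t-\sigma b^{-2}\Im w)
\]
preserves $\alpha$. Hence
\[G_\sigma=T^{-1}\circ A_\sigma\circ T\]
is a contact isotopy of $\{|z|<1\}$, with $G_0=\mathrm{id}$, that commutes
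with $t\mapsto t+2\pi$. It satisfies
\begin{equation}\label{onV}
G_\sigma(0,t)=(\sigma b^{-1}\e^{-it},\,t),\qquad
\lambda_{G_\sigma}(0,t)=\frac1{1+\sigma^2}.
\end{equation}
As $\sigma\to\infty$, these helices tend to a horizontal one.

\begin{lemma}\label{model}
There is an absolute constant $m_1\ge1$ such that, for all $\sigma\ge0$,
the matrix $N=b\,M_{G_\sigma}$ satisfies
\[
|N|\le m_1,\qquad |N^{-1}|\le m_1,\qquad |\nabla N|\le m_1b
\qquad\text{on }U_{1/(4b)}.
\]
\end{lemma}

\begin{proof}
A horizontal vector at $(w,t)$ with $dw=v$ has $dt=-\Im(\bar wv)$.
Differentiating \eqref{twist} therefore gives
\begin{equation}\label{MT}
M_{T^{-1}}(w,t)\,v=\frac{\e^{-it}}{\sqrt{1+|w|^2}}
\Big(v+iw\Im(\bar wv)-\frac{w\Re(\bar wv)}{1+|w|^2}\Big).
\end{equation}
Set $\eps=1/b$ and $\tau=\sigma/b$, so that $\eps^2+\tau^2=1$. For
$(z,t)\in U_{\eps/4}$, write $T(z,t)=(\eps\zeta,t)$. Then
$\zeta=\zeta_1+i\zeta_2$ has $|\zeta|\le\frac13$, and
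$A_\sigma T(z,t)=(w,t')$ with
\[
w=\eps^{-1}u+i\eps^3\zeta_2,\qquad u=\tau+\zeta_1,\qquad
t'=t-\tau\eps^2\zeta_2.
\]
The quantity
\[Q=\eps^2(1+|w|^2)=\eps^2+u^2+\eps^8\zeta_2^2\]
lies in $[\frac49,2]$, because $(\eps,u)$ is within $\frac13$ of the unit
vector $(\eps,\tau)$. Substituting in \eqref{MT}, we find
$N=\e^{-it'}FM_T$, where
\[
F=\frac1{\sqrt Q}\begin{pmatrix}
\eps^4\zeta_2^2+(1+\eps^6\zeta_2^2)/Q & -\eps^4u\zeta_2(1+\eps^2/Q)\\[3pt]
-u\zeta_2(1+\eps^2/Q) & \eps^2+u^2-\eps^{10}\zeta_2^2/Q
\end{pmatrix}.
\]
Moreover, $\det F=b^2\lambda_{T^{-1}}(w,t')=1/Q$.

The matrix $F$ is a smooth function of $(\eps,\tau,\zeta)$ on a compact
set that includes $\eps=0$. So $F$, $F^{-1}$ and the $\zeta$-derivatives
of $F$ are uniformly bounded. By periodicity, $M_T^{\pm1}$ and
$\nabla M_T$ are bounded on $U_{1/4}$. Finally $|\nabla\zeta|\le Cb$ and
$|\nabla t'|\le C$, and the lemma follows.
\end{proof}

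To treat several lines at once, we need translates of a helix to remain
apart throughout the isotopy. Put
\[
\Theta_\tau(a,t)=L_a(\tau\e^{-it},t)
=\big(a+\tau\e^{-it},\ t+\tau\Im(a\e^{it})\big).
\]

\begin{lemma}\label{apart}
There are $r_0\in(0,\frac12]$ and $c_0>0$ such that, for $0\le\tau\le1$
and $|a|,|a'|\le r_0$, the Euclidean distance between the curves
$\Theta_\tau(a,\R)$ and $\Theta_\tau(a',\R)$ is at least $c_0|a-a'|$.
\end{lemma}

\begin{proof}
Consider $(\tau,a,t)\mapsto(\tau,\Theta_\tau(a,t))$ as a self-map of
$\R\times(\He/2\pi\Z)$. On the compact set $\{0\le\tau\le1,\ a=0\}$ it is
injective, with Jacobian $1+\tau^2$. It is therefore bi-Lipschitz on a
neighbourhood of that set.
\end{proof}

\section{Vertical lines over a Cantor set}\label{lines}

Let $\cD_n$ be the family of $k^n$ disjoint closed discs of radius
$\rho^n$ at the $n$th stage of the construction of $E$. If $D\in\cD_n$ has
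centre $c$, then $s_D=L_c\circ\delta_{\rho^n}$ maps $U$ onto $D\times\R$.
Comparing areas shows that $k\rho^2<1$.

\begin{lemma}\label{compress}
Let $0<r<1$, and let $n$ be sufficiently large in terms of $r$ and $E$.
For every $R$ with $1\le R\le r\rho^{-n}/8$, there is an admissible map
$\Phi$ such that, for all $D\in\cD_n$,
\begin{itemize}
\item $\Phi(D\times\R)\subset U_r$;
\item $M_{\Phi\circ s_D}=\rho^nR^{-1}N_D$ on $U$, where $|N_D|$,
$|N_D^{-1}|$ and $|\nabla N_D|$ are at most $m_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\kappa=2\rho^n/r$ and $\sigma_1=\sqrt{R^2-1}$. Then
$\kappa\le1/(4R)$, so Lemma~\ref{model} applies on $U_\kappa$ for every
$\sigma\le\sigma_1$. Fix $A>\max\{2,8m_1/c_0\}$. Since
$k^n\kappa^2\to0$, for large $n$ we can choose points $a_D$, indexed by
$D\in\cD_n$, with $|a_D|\le r_0$ and mutual distances at least $A\kappa$.

A radial segment of $U_\kappa$ is sent by $G_\sigma$ to a horizontal curve
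in $U$ of length at most $m_1\kappa$. Its Euclidean length is at most
$2m_1\kappa$, and $L_{a_D}$ is $2$-Lipschitz in the Euclidean metric.
Hence $L_{a_D}G_\sigma(U_\kappa)$ lies within Euclidean distance
$4m_1\kappa$ of $\Theta_{\sigma/b}(a_D,\R)$. By Lemma~\ref{apart}, these
sets are pairwise disjoint for each $\sigma\le\sigma_1$. They lie in
$\{|z|<2\}$. Isotopy extension now gives a $2\pi$-periodic
contactomorphism $\Phi_0$, supported in $\{|z|<2\}$, with
\[
\Phi_0\circ L_{a_D}=L_{a_D}\circ G_{\sigma_1}\quad\text{on }U_\kappa.
\]

Let $\Gamma$ be the map of Example~\ref{gather} that translates each $D$
to the disc of radius $\rho^n$ centred at $ra_D/2$. These discs are
disjoint because $A>2$. Define
\[\Phi=\delta_{r/2}\circ\Phi_0\circ\delta_{2/r}\circ\Gamma.\]
This map is admissible. On $U$, we have
\[
\Phi\circ s_D=\delta_{r/2}\circ L_{a_D}\circ G_{\sigma_1}\circ
L_{(0,t_D)}\circ\delta_\kappa
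\]
for some $t_D\in\R$, which gives the first assertion. It also shows that
$N_D=N\circ L_{(0,t_D)}\circ\delta_\kappa$, with $N$ as in
Lemma~\ref{model} for $b=R$. Thus $|N_D^{\pm1}|\le m_1$ and
$|\nabla N_D|\le\kappa m_1R\le m_1$.
\end{proof}

The admissibility constant of $\Phi$ depends on $n$, but $m_1$ does not.
This is what allows the next step to be repeated indefinitely. Put
$m_0=9m_1^2$.

\begin{prop}\label{step}
Let $1<\beta<2$. There are $n$ and $K$ with the following property, where
$\varrho=\rho^n$. For every $P\in\cP(m_0)$ there is a $K$-admissible map
$\Xi$ such that
\[
\varrho^{-2\beta}(\Xi\circ s_D)^*P\in\cP(m_0)\qquad
\text{for all }D\in\cD_n.
\]
\end{prop}

\begin{proof}
We use Theorem~\ref{normalize}, which is proved independently in the next
section. It provides constants $K_0$ and $r$, depending only on $m_0$, and
a $K_0$-admissible map $\Psi$ such that $P'=2m_0\Psi^*P$ satisfies
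$\frac14I\le P'\le4I$ on $U_r$. Also $|\nabla P'|\le C_0$ on $U$, where
$C_0$ depends only on $m_0$.

Set $R=(2m_0)^{-1/2}\varrho^{1-\beta}$. Since $1<\beta<2$, we have
$1\le R\le r\varrho^{-1}/8$ for large $n$. Take $\Phi$ from
Lemma~\ref{compress}, noting that it does not depend on $P$, and let
$\Xi=\Psi\circ\Phi$. By the choice of $R$,
\[
\varrho^{-2\beta}(\Xi\circ s_D)^*P=N_D^\top\,(P'\circ\Phi\circ s_D)\,N_D.
\]
The eigenvalues of this matrix lie between $(4m_1^2)^{-1}$ and $4m_1^2$.
Its horizontal gradient is at most $8m_1^2+C_0m_1^3\varrho/R$, which is
less than $m_0$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $n,K,\varrho$ as above. For a word $w=D_1\cdots D_j$ in the alphabet
$\cD_n$, put $s_w=s_{D_1}\circ\dots\circ s_{D_j}$. The sets $s_w(U)$ with
$|w|=j$ are the tubes over the discs of $\cD_{jn}$. Let $W_j$ be their
union, so that $W_0=U$ and $\bigcap_jW_j=E\times\R$.

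Start with $P_\emptyset=I$. Given $P_w\in\cP(m_0)$, let $\Xi_w$ be the map
supplied by Proposition~\ref{step}, and set
\[P_{wD}=\varrho^{-2\beta}(\Xi_w\circ s_D)^*P_w\in\cP(m_0).\]
Let $g_j$ be the contactomorphism equal to $s_w\circ\Xi_w\circ s_w^{-1}$
on $s_w(U)$ for $|w|=j$, and to the identity outside $W_j$. Define
$f_0=\mathrm{id}$ and $f_{j+1}=f_j\circ g_j$. On $U$ we have
$f_{j+1}\circ s_{wD}=f_j\circ s_w\circ\Xi_w\circ s_D$, so by induction
\[(f_j\circ s_w)^*I=\varrho^{2\beta j}P_w,\qquad |w|=j.\]
Both singular values of $M_{f_j}$ are therefore comparable to
$\varrho^{j(\beta-1)}$ on $W_j$, uniformly in $j$. The same holds for
$M_{f_{j+1}}$ on $W_j$, since $g_j$ preserves $W_j$ and
$|M_{g_j}^{\pm1}|\le K$. Outside $W_{j+1}$, all the maps $f_i$ with $i>j$
coincide.

Since $E$ is a compact subset of the open unit disc, self-similarity gives
$\dist(z,E)\ge c\varrho^j$ outside the interior of $W_j$. Inside $W_j$, we
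have $\dist(z,E)\le2\varrho^j$. It follows that both singular values of
$M_{f_i}(z,t)$ are comparable to
\begin{equation}\label{singular}
\max\big\{\varrho^i,\ \min\{1,\dist(z,E)\}\big\}^{\beta-1},
\end{equation}
uniformly in $i$ and $(z,t)$.

In particular, the $f_i$ are uniformly Lipschitz and uniformly
quasisymmetric. As $d(p,g_j(p))\le K\varrho^j$, they converge uniformly.
They are the identity outside $U$, so the limit $f$ is a quasisymmetric
homeomorphism. Near any point off $E\times\R$, the sequence is eventually
constant, and \eqref{singular} gives the assertion about $J_f$.

Now let $p\in E\times\R$ and $r=d(p,q)\in(0,1]$. If $\varrho^i\le r$, then
$J_{f_i}\le Cr^{4(\beta-1)}$ on $B(p,r)$. Let $j$ be least with
$4\varrho^j\le r$. A horizontal segment of length at most $2\varrho^j$
joins $p$ to $\partial W_j$. Around its endpoint there is a ball in
$B(p,r)$, of radius comparable to $r$, on which $\dist(z,E)\asymp r$.
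Consequently
\[\int_{B(p,r)}J_{f_i}\asymp r^{4\beta}.\]
Apply \eqref{volume} to $f_i$ and let $i\to\infty$ to obtain
\eqref{power}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dimension}]
Let $\nu$ be the natural self-similar probability measure on $E$. A disc
of radius $r\le1$ centred on $E$ has measure $\asymp r^\ell$. Hence
$\mu=\nu\times dt$ satisfies $\mu(B(p,r))\asymp r^{2+\ell}$ for
$p\in E\times\R$ and $r\le1$, and $\dim(E\times\R)=2+\ell$. By
\eqref{power}, the image of this set has dimension $(2+\ell)/\beta$.
Letting $\beta\to2$ gives the upper bound.

The lower bound is trivial if $\ell=0$. Otherwise we use Pansu's
length--area argument \cite{Pa1}. Let $f$ be any quasiconformal map, and
let $Z=E\times[0,1]$. From a finite cover of $f(Z)$ by small balls centred
on $f(Z)$, extract disjoint balls $B(f(p_i),s_i)$ whose triples still
cover. Write $p_i=(z_i,t_i)$. By quasisymmetry, there are radii $r_i$ and
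a constant $A$, depending only on $f$, with
\[
f(B(p_i,r_i))\subset B(f(p_i),s_i),\qquad
B(f(p_i),3s_i)\subset f(B(p_i,Ar_i)).
\]
The balls $B(p_i,r_i)$ are small and disjoint, so
$\sum r_i^{2+\ell}\le C$.

The curves $f(\{z\}\times[0,1])$, $z\in E$, have diameters bounded below.
Thus $\sum_{|z-z_i|\le Ar_i}s_i\ge c$ for every $z\in E$. Integrating
against $\nu$ and applying H\"older's inequality with exponent
$s=1+\ell/2$, we get
\[
c\le C\sum s_ir_i^\ell\le
C\Big(\sum s_i^{\,s}\Big)^{1/s}\Big(\sum r_i^{2+\ell}\Big)^{\ell/(2+\ell)}.
\]
So $f(Z)$ has positive $s$-dimensional Hausdorff measure.
\end{proof}

\section{The normalization of a metric along the axis}\label{normal}

This section depends only on Section~\ref{review} and formula
\eqref{onV}. Its purpose is to replace an arbitrary bound $m$ on a metric
by an absolute one, at the cost of shrinking the tube.

\begin{theorem}\label{normalize}
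For each $m\ge1$ there are $K_0$ and $r\in(0,1)$ with the following
property. Every $P\in\cP(m)$ admits a $K_0$-admissible map $\Psi$ such
that
\[\tfrac14I\le2m\,\Psi^*P\le4I\qquad\text{on }U_r.\]
\end{theorem}

We first correct the area form, and then the conformal class. Observe that
if $P\in\cP(m)$, $|z|\le1$ and $|t-t'|\le1$, then
\begin{equation}\label{holder}
|P(z,t')-P(0,t)|\le Cm\big(|z|+|t-t'|^{1/2}\big).
\end{equation}
Indeed, one can join the two points within $U$ by a radial segment and the
horizontal lift of a circle through the origin enclosing area $|t-t'|/2$.

\begin{lemma}\label{area}
For $P\in\cP(m)$ there is a $K_1(m)$-admissible map $\Psi_1$ such that
$P_1=2m\,\Psi_1^*P$ satisfies $\frac12\le\det P_1\le2$ on $V$.
\end{lemma}

\begin{proof}
Implicit constants depend only on $m$. By isotopy extension, there is a
$2\pi$-periodic Hamiltonian $h_\sigma$, $0\le\sigma\le2m$, supported in a
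fixed smaller tube inside $U$, whose flow $F_\sigma$ agrees with
$G_\sigma$ near $V$. Define $s_0\colon\R\to[1,2m]$ by
\[1+s_0(t)^2=2m\sqrt{\det P(0,t)}.\]
For small $\eps>0$, let $s$ be the convolution of $t\mapsto s_0(\eps^2t)$
with a fixed non-negative mollifier supported in $[-1,1]$. By
\eqref{holder},
\begin{equation}\label{slow}
s(t)=s_0(\eps^2t)+O(\eps),\qquad s',\ s'',\ s'''=O(\eps).
\end{equation}

Let $F$ be the time-one map of the Hamiltonian
\[H_u(z,t)=s(t)\,h_{us(t)}(z,t),\qquad 0\le u\le1.\]
Its derivatives up to order three are uniformly bounded. Hence $F$ is
admissible, with constant independent of $P$ and $\eps$.

Fix $t_0$ and put $\sigma=s(t_0)$. The frozen Hamiltonian
$\sigma h_{u\sigma}$ has time-one map $F_\sigma$. The two trajectories
starting at $(0,t_0)$ remain in a region $|t-t_0|\le C$, on which the two
Hamiltonians differ by $O(\eps)$ in $C^2$, by \eqref{slow}. Gronwall's
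inequality shows that the trajectories differ by $O(\eps)$. By
\eqref{ham}, $\log\lambda_F(0,t_0)$ is the integral of $\partial_tH_u$
along the trajectory. Comparison with \eqref{onV} therefore gives
\[\lambda_F(0,t_0)=\frac{1+O(\eps)}{1+s(t_0)^2}.\]

Put $\Psi_1=\delta_\eps\circ F\circ\delta_\eps^{-1}$. It moves $(0,t)$ by
$O(\eps)$ in $z$ and by $O(\eps^2)$ in $t$. Using \eqref{holder} and
\eqref{slow}, we obtain
\[
\det(\Psi_1^*P)(0,t)=\lambda_{\Psi_1}(0,t)^2\det P(\Psi_1(0,t))
=\frac{1+O(\eps)}{(2m)^2}.
\]
It remains to fix $\eps$ small in terms of $m$.
\end{proof}

\begin{lemma}\label{shape}
Let $P_1\in\cP(m')$ satisfy $\frac12\le\det P_1\le2$ on $V$. There is a
$K_2(m')$-admissible map $\Psi_2$ with $\frac12I\le\Psi_2^*P_1\le2I$ on
$V$.
\end{lemma}

\begin{proof}
Write $p(t)=P_1(0,t)$, and consider the trace-free symmetric matrix
\[S_0=-\tfrac12\log\big(p/\sqrt{\det p}\,\big).\]
Then $\e^{S_0}p\,\e^{S_0}=\sqrt{\det p}\;I$ has eigenvalues in
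$[2^{-1/2},2^{1/2}]$. By \eqref{holder}, we can mollify $S_0$ at a scale
depending only on $m'$ to obtain a trace-free symmetric $S(t)$ with
\[\tfrac12I\le\e^{S}p\,\e^{S}\le2I.\]
The derivatives of $S$ up to order three are bounded in terms of $m'$.

Since $S(t)$ is trace-free, there is a function $q(z,t)$, a quadratic form
in $z$, with $\frac12(-\partial_yq,\partial_xq)=S(t)z$. Let $\chi(z)$ be a
cut-off function, supported in $\{|z|\le\frac12\}$ and equal to $1$ near
$0$. Let $\Psi_2$ be the time-one map of the Hamiltonian $\chi q$. It is
admissible, with constant depending only on $m'$.

By \eqref{ham}, the generating field has $z$-component $S(t)z+O(|z|^3)$
and $t$-component $O(|z|^2)$. So $\Psi_2$ fixes $V$ pointwise, and
$M_{\Psi_2}(0,t)=\e^{S(t)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{normalize}]
The metric $P_1$ of Lemma~\ref{area} lies in $\cP(m')$ with $m'=m'(m)$.
Apply Lemma~\ref{shape} to it, and set $\Psi=\Psi_1\circ\Psi_2$. Then
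$2m\,\Psi^*P=\Psi_2^*P_1$ lies between $\frac12I$ and $2I$ on $V$, and its
horizontal gradient is bounded in terms of $m$. Integrating along radial
segments gives the claim for a sufficiently small $r=r(m)$.
\end{proof}

\section{The vertical axis revisited}\label{axis}

We now turn to rectifiability. Here a contact embedding is only required
to preserve $\ker\alpha$. It still preserves the orientation
$\alpha\wedge d\alpha$, which is used to define linking numbers.

The Thurston--Bennequin number $\tb$ of a Legendrian knot is its linking
number with a push-off transverse to the contact planes. We use two
classical results.
\begin{itemize}
\item A Legendrian unknot in the standard contact $S^3$ has $\tb\le-1$
\cite{Be}.
\item Let $\Lambda$ be a compact subset of a manifold $N$, with a
relatively compact open neighbourhood $N'$. Every topological embedding
$N'\to N$ sufficiently close to the inclusion agrees on $\Lambda$ with a
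compactly supported homeomorphism of $N$. This follows from
\cite[Theorem~5.1]{EK}.
\end{itemize}
Bennequin's inequality is known to prevent Legendrian knots from being
squeezed onto transverse ones; see \cite{DS}. The next proposition adapts
that idea to approximations defined only off the knot.

In $S^3\subset\C^2$, consider the Legendrian circle
$\Lambda_0=S^3\cap\R^2$ and the transverse circle $O=\{z_2=0\}$.

\begin{prop}\label{sphere}
No homeomorphism $h$ of $S^3$ with $h(\Lambda_0)=O$ is a uniform limit of
contact embeddings on every relatively compact open subset of
$S^3\setminus\Lambda_0$.
\end{prop}

\begin{proof}
Suppose that $h$ is such a limit. Then it preserves orientation.

The coordinates $z=z_2/|z_1|$ and $t=\arg z_1$ identify $\{z_1\ne0\}$ with
the contact manifold $\He/2\pi\Z$, and $O$ with its axis. Thus
\eqref{twist} defines a contact embedding $T$ of the solid torus
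$W=\{|z|<1\}$ into $S^3$, fixing $O$. Up to isotopy, $T$ is one full twist
of $W$. It sends a circle $z=\text{const}\ne0$, which has linking number
$0$ with $O$, to a Hopf fibre, which has linking number $1$. Hence
\begin{equation}\label{link}
\lk(T(A),T(A'))=\lk(A,A')+1
\end{equation}
for disjoint knots $A,A'\subset W$ representing the same generator of
$H_1(W)$.

The Legendrian circles $\Lambda_u=\e^{iu}\Lambda_0$, $0\le u<\pi$, are
disjoint and have pairwise linking number $-1$. Choose an open tubular
neighbourhood $N$ of $\Lambda_0$ with $h(N)\subset W$. Choose a small
$u>0$ so that $\Lambda_v\subset N$ for $0\le v\le2u$. The annulus
$\mathcal A=\bigcup_{u\le v\le2u}\Lambda_v$ is transverse to the contact
planes.

Let $\psi$ be a contact embedding, uniformly close to $h$, of a relatively
compact neighbourhood $N'$ of $\mathcal A$ in $N\setminus\Lambda_0$. The
annulus $T\psi(\mathcal A)$ gives the contact framing of the Legendrian
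knot $\Lambda'=T\psi(\Lambda_u)$. By \eqref{link} and the closeness of
$\psi$ to $h$,
\[
\tb(\Lambda')=\lk\big(\psi(\Lambda_u),\psi(\Lambda_{2u})\big)+1
=\lk\big(h(\Lambda_u),h(\Lambda_{2u})\big)+1=0.
\]

On the other hand, a compactly supported homeomorphism of $N$ takes
$\Lambda_0$ to $\Lambda_u$. By \cite{EK}, another takes $\Lambda_u$ to
$h^{-1}\psi(\Lambda_u)$. Conjugating their composition by the embedding
$T\circ h\colon N\to S^3$, and extending by the identity, we obtain a
homeomorphism of $S^3$ taking $O$ to $\Lambda'$. The smooth knot
$\Lambda'$ thus has infinite cyclic group, and is an unknot. This
contradicts Bennequin's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Suppose that the image of a segment of $V$ is rectifiable, and parametrize
it by arc length as $c(u)$. By \cite{Pa2}, $c$ has a horizontal line as
tangent at almost every point. Compose $f$ with isometries, preserving $V$
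in the source, and shift the parameter. We may then assume that $0$ is an
interior parameter, that $f(0)=c(0)=0$, and that
\[\delta_{1/\eps}\,c(\eps u)\to(u,0)\qquad\text{as }\eps\to0,\]
locally uniformly in $u\in\R$.

Write $f^{-1}(c(\eps))=(0,\pm r_\eps^2)$, where the sign is independent of
$\eps>0$. The maps $f_\eps=\delta_{1/\eps}\circ f\circ\delta_{r_\eps}$ are
uniformly quasisymmetric, fix $0$, and satisfy $f_\eps(0,\pm1)\to(1,0)$. A
subsequence converges, together with its inverses, to a homeomorphism $g$.
Its inverse $h$ maps the $x$-axis $\Lambda$ into $V$. The image is both
closed and open in $V$, so $h(\Lambda)=V$.

Dilations preserve $V$ and the contact structure. By a diagonal argument,
$g$ is a uniform limit of contact embeddings $\varphi_i$ on any given
relatively compact open set $\Omega\subset\He\setminus V$. By degree
theory, each compact subset of $g(\Omega)$ lies in $\varphi_i(\Omega)$ for
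large $i$, and $\varphi_i^{-1}\to h$ uniformly on it. So $h$ has the same
approximation property on $\He\setminus\Lambda$.

The Cayley transform identifies $\He\cup\{\infty\}$ with $S^3$, preserving
the contact structure \cite{KR}. It takes $V\cup\{\infty\}$ to $O$, and
$\Lambda\cup\{\infty\}$ to $\Lambda_0$. Extending $h$ by
$h(\infty)=\infty$ contradicts Proposition~\ref{sphere}.
\end{proof}

These results also bear on the problem of prescribing a Jacobian.

\begin{cor}\label{weights}
The weight $\min\{1,|z|\}^a$ is comparable to the Jacobian of a
quasiconformal homeomorphism of $\He$ if $0<a<4$, and is not if $a>4$. For
$a=4$, it is not comparable to the Jacobian of any map satisfying the
hypothesis of Theorem~\ref{rigid}.
\end{cor}

\begin{proof}
For $0<a<4$, apply Theorem~\ref{main} with $E=\{0\}$ and $\beta=1+a/4$.
Conversely, if $J_f$ is comparable to the weight, then \eqref{volume}
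gives
\[d(f(0,t),f(0,t'))\le C|t-t'|^{(4+a)/8},\qquad |t-t'|\le1.\]
For $a>4$ this forces $f|_V$ to be constant. For $a=4$ it makes $f(V)$
locally rectifiable.
\end{proof}

\subsection{Conclusion}
The global conformal dimension of $V$ is one, and among limits of
contactomorphisms the rectifiable endpoint cannot be reached. What remains
of the Heinonen--Semmes question is therefore a matter of contact
rigidity. A positive answer would require a quasiconformal map that cannot
be approximated by contact embeddings on some relatively compact open set
away from the axis.

\begin{thebibliography}{99}

\bibitem{AY} G.~Antonelli, R.~Young, \emph{Vertical curves and vertical
fibers in the Heisenberg group}, preprint, 2024.

\bibitem{Au} A.~D.~Austin, \emph{Logarithmic potentials and quasiconformal
flows on the Heisenberg group}, Adv. Math. (2020).

\bibitem{Ba} Z.~M.~Balogh, \emph{Hausdorff dimension distribution of
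quasiconformal mappings on the Heisenberg group}, J. Anal. Math.
\textbf{83} (2001), 289--312.

\bibitem{BTW} Z.~M.~Balogh, J.~T.~Tyson, K.~Wildrick, \emph{Frequency of
Sobolev dimension distortion of horizontal subgroups in Heisenberg
groups}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{17} (2017),
655--683.

\bibitem{Be} D.~Bennequin, \emph{Entrelacements et \'equations de Pfaff},
Ast\'erisque \textbf{107--108} (1983), 87--161.

\bibitem{CT} L.~Capogna, P.~Tang, \emph{Uniform domains and quasiconformal
mappings on the Heisenberg group}, Manuscripta Math. \textbf{86} (1995),
267--281.

\bibitem{DT} G.~David, T.~Toro, \emph{Reifenberg flat metric spaces,
snowballs, and embeddings}, Math. Ann. \textbf{315} (1999), 641--710.

\bibitem{DS} G.~Dimitroglou Rizell, M.~G.~Sullivan, \emph{$C^0$-limits of
Legendrian knots}, Trans. Amer. Math. Soc. Ser. B \textbf{11} (2024).

\bibitem{EK} R.~D.~Edwards, R.~C.~Kirby, \emph{Deformations of spaces of
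imbeddings}, Ann. of Math. \textbf{93} (1971), 63--88.

\bibitem{EKP} Y.~Eliashberg, S.~S.~Kim, L.~Polterovich, \emph{Geometry of
contact transformations and domains: orderability versus squeezing}, Geom.
Topol. \textbf{10} (2006), 1635--1747.

\bibitem{Ge} H.~Geiges, \emph{An Introduction to Contact Topology},
Cambridge University Press, 2008.

\bibitem{HK} J.~Heinonen, P.~Koskela, \emph{Definitions of
quasiconformality}, Invent. Math. \textbf{120} (1995), 61--79.

\bibitem{HS} J.~Heinonen, S.~Semmes, \emph{Thirty-three yes or no
questions about mappings, measures, and metrics}, Conform. Geom. Dyn.
\textbf{1} (1997), 1--12.

\bibitem{KR} A.~Kor\'anyi, H.~M.~Reimann, \emph{Foundations for the theory
of quasiconformal mappings on the Heisenberg group}, Adv. Math.
\textbf{111} (1995), 1--87.

\bibitem{Mo} J.~Moser, \emph{On the volume elements on a manifold}, Trans.
Amer. Math. Soc. \textbf{120} (1965), 286--294.

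\bibitem{Na} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math.
\textbf{60} (1954), 383--396.

\bibitem{Pa1} P.~Pansu, \emph{Dimension conforme et sph\`ere \`a l'infini
des vari\'et\'es \`a courbure n\'egative}, Ann. Acad. Sci. Fenn. Ser. A I
Math. \textbf{14} (1989), 177--212.

\bibitem{Pa2} P.~Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et
quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math.
\textbf{129} (1989), 1--60.

\bibitem{Ty} J.~T.~Tyson, \emph{Global conformal Assouad dimension in the
Heisenberg group}, Conform. Geom. Dyn. \textbf{12} (2008), 32--57.

\end{thebibliography}

\end{document}
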